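\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\sos}{\text{\sc SoS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}[1]{\mathbf{1}[#1]}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\supp}{supp}

\title{Pitch Inequalities, Chv\'atal-Gomory Cuts and Compact Linear Programs for General Covering Problems}
\author{Claude}
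\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For set cover, all valid inequalities of bounded pitch are implied by a linear program of polynomial size. For 0/1 covering problems with arbitrary non-negative coefficients only quasi-polynomial size was known, even for one constraint and pitch one.

We remove the restriction on the coefficients. For every covering problem with $m$ constraints and $n$ variables we give a high degree Sum-of-Squares relaxation and an efficiently constructible linear program, both of size $m^\pi n^{O(\pi)}$, that imply all valid inequalities of pitch at most $\pi$. We show that the exponent is optimal up to a constant factor. As a consequence, any fixed Chv\'atal-Gomory closure of a general covering problem can be approximated to any fixed precision in polynomial time. We also obtain a linear program of size $n^{O(1/\eps)}$ for min-knapsack that is independent of the objective function and has integrality gap $1+\eps$. This extends to any fixed number of constraints.
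\end{abstract}

\section{Introduction}

A 0/1 covering problem asks to minimize a non-negative linear function over $\{x\in\{0,1\}^n: Ax\ge b\}$, where the $m\times n$ matrix $A$ and the vector $b$ are non-negative. Set cover is the case where $A$ has 0/1 entries and $b$ is the all-one vector. Min-knapsack is the case $m=1$. The standard lift-and-project and Sum-of-Squares ($\sos$) hierarchies can need many levels to derive very simple inequalities for these problems (see \cite{BZ04,Mas}).

Bienstock and Zuckerberg \cite{BZ04} proposed to grade the valid inequalities by their \emph{pitch}. For set cover and any fixed $\pi$, they constructed a polynomial-size relaxation that implies all valid inequalities of pitch at most $\pi$. They also showed that such a relaxation approximates the Chv\'atal-Gomory (CG) closures of fixed rank \cite{BZ06}. Mastrolilli \cite{Mas} obtained the set cover theorem from $\sos$ certificates over a small set of high degree polynomials, and asked whether it extends to general non-negative matrices. Another short proof for set cover is in \cite{BZ18}.

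The strongest result on this question that we know of is due to Fiorini, Huynh and Weltge \cite{FHW}, who turn any monotone formula for the feasible set into a hierarchy of relaxations. Their size is $2n(mn)^\pi$ for set cover, and it stays polynomial for polynomially bounded integer coefficients. For general coefficients it is $(mn^{O(\log n)})^\pi$, through the formulas of Beimel and Weinreb \cite{BW} for weighted threshold functions. Polynomial size was open already for $m=\pi=1$, that is, for the cover inequalities of a single knapsack constraint. Separating these inequalities is NP-hard \cite{KNT}, but as remarked in \cite{FHW} this does not exclude a small linear program that implies them all. The recent work of Eisenbrand, Fiorini, Rohwedder and Wei \cite{EFRW} approximates CG closures by polynomial-size linear programs for general \emph{packing} problems.

The same quasi-polynomial bound appears for min-knapsack. Bazzi, Fiorini, Huang and Svensson \cite{BFHS} gave a relaxation of size $(1/\eps)^{O(1)}n^{O(\log n)}$ with integrality gap $2+\eps$, and left open whether any constant gap is possible in polynomial size. Earlier, Pritchard \cite{Pri} had asked for gap $1+\eps$ with any fixed number of covering constraints. In both questions the relaxation must be independent of the objective function; without this requirement the answer was known \cite{BM,Pri}.

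In this paper we answer these questions for 0/1 problems. For arbitrary $A,b\ge0$ and every $\pi\ge1$, we construct a linear program of size $m^\pi n^{O(\pi)}$ that implies every valid inequality of pitch at most $\pi$, with no loss in the right-hand side. Size $n^{\Omega(\pi)}$ is necessary, even for set cover. From the same construction we get a $(1+\eps)$-approximation of the $t$-th CG closure in size $(mn)^{O(t/\eps)}$, and a $(1+\eps)$-approximation of the integer hull in size $(mn)^{O(m^2/\eps)}$.

We do not construct small monotone formulas for weighted threshold functions. We show that a weaker object is enough: a way of writing the constant $1$ as a non-negative combination of few functions, each of which points to a variable that equals one. A telescoping sum gives such an expression with coefficients of both signs. The main work is to remove the negative terms.

\paragraph{Paper Structure}
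Section~\ref{sect:prelim} fixes the notation. Section~\ref{sect:unity} constructs the partition of unity for one knapsack constraint. The main result, Theorem~\ref{th:main}, is proved in Section~\ref{sect:pitch}, and the matching lower bound in Section~\ref{sect:lb}. Section~\ref{sect:cg} treats CG-cuts and min-knapsack. Section~\ref{sect:concl} contains a consequence for secret sharing and some open questions.

\section{Certificates, Relaxations and Formulas}\label{sect:prelim}

Throughout, $n\ge2$, $A\in\Q_+^{m\times n}$ has rows $A_1,\dots,A_m$, and $b\in\Q^m_+$. We put
\[
P:=\{x\in[0,1]^n:Ax\ge b\},\qquad \F:=P\cap\{0,1\}^n,
\]
and assume $\F\ne\emptyset$. An inequality is \emph{valid} if it holds on $\F$. A \emph{relaxation} is a convex set containing $\F$. We write $[n]=\{1,\dots,n\}$, and $\ind{\cdot}$ for the 0/1 truth value of a statement. Logarithms are binary.

\begin{definition}[\cite{BZ04}]
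An inequality $c^\top x\ge\delta$ with $c\ge0$ has \emph{pitch at most $\pi$} if $\sum_{i\in I}c_i\ge\delta$ for every $I\subseteq\supp(c)$ with $|I|=\pi$.
\end{definition}

\paragraph{Sum of Squares Certificates}
We identify functions on $\{0,1\}^n$ with multilinear polynomials. Let $\Ss$ be a finite set of them. An \emph{$\Ss$-$\sos$ certificate} for $c^\top x\ge\delta$ is an identity
\[
c^\top x-\delta=s_0(x)+\sum_{r=1}^m s_r(x)(A_rx-b_r)\qquad\text{on }\{0,1\}^n,
\]
where each $s_r$ is a sum of squares of elements of the span of $\Ss$. Every inequality with such a certificate holds on the \emph{$\Ss$-$\sos$ relaxation}, a semidefinite program with matrices of order at most $|\Ss|$; see \cite[Section 2]{Mas}.

\paragraph{Extended Formulations}
An \emph{extended formulation} of a polytope $Q\subseteq[0,1]^n$ is a linear system, in $x$ and further variables, whose projection onto $x$ is $Q$. We always include $0\le x\le1$ in the system. Its \emph{size} is the number of variables plus the number of constraints. Multiplying all right-hand sides by a new variable $t\ge0$ gives a description of
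\[
\cone(Q):=\{(t,tx):t>0,\ x\in Q\}\cup\{0\},
\]
also when $Q$ is empty. It follows that $\conv(Q\cup Q')$ has an extended formulation whose size is linear in the sum of the sizes for $Q$ and $Q'$ \cite{Bal}.

\paragraph{Monotone Formulas}
A \emph{monotone formula} is either a constant, or a binary tree with $\wedge$ and $\vee$ at the inner nodes and variables at the leaves. We use two classical facts. In both, the formula has size $n^{O(1)}$ and is computable in polynomial time.
\begin{enumerate}
\item[(F1)] For $u\in\{0,\dots,n\}^n$ and an integer $V$, there is a monotone formula for $\ind{u^\top x\ge V}$.
\item[(F2)] For rational $w,\tau$ and integers $k,s$, there is a monotone formula that agrees with $\ind{\sum_{i<k}w_ix_i\ge\tau}$ on all $x\in\{0,1\}^n$ with $\sum_{i<k}x_i=s$.
\end{enumerate}
For (F1), feed $u_i$ copies of each $x_i$ into a sorting network of logarithmic depth \cite{AKS}. For (F2), first replace $w,\tau$ by equivalent integers with $n^{O(1)}$ bits \cite{FT}. Carry-save addition then gives a formula of depth $O(\log n)$ with negations at the leaves only. Following Berkowitz \cite{Ber}, replace each $\neg x_j$ by the formula for $\ind{\sum_{i<k,\,i\ne j}x_i\ge s}$.

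\section{A Partition of Unity for a Knapsack Constraint}\label{sect:unity}

In this section we consider one constraint, with $w\in\Q^n_+$ and $D\in\Q$:
\[
K:=\{x\in\{0,1\}^n:w^\top x\ge D\}.
\]
A set $J\subseteq[n]$ is a \emph{cover} if $\sum_{i\notin J}w_i<D$. Every $x\in K$ has $x_i=1$ for some $i\in J$. The following theorem says that one small family of functions witnesses this for all covers.

\begin{theorem}\label{th:unity}
There is a family $\G$ of $n^{O(1)}$ functions $g:K\to\{0,1\}$, each with a label $i(g)\in[n]$ such that $g(x)\le x_{i(g)}$, with the following property. For every cover $J$ there are $\lambda_g\ge0$ such that
\begin{equation}\label{eq:unity}
1=\sum_{g\in\G:\ i(g)\in J}\lambda_g\,g(x)\qquad\text{for all }x\in K.
\end{equation}
\end{theorem}

We order the variables so that $w_1\ge\dots\ge w_n$, and put $\ell:=\lceil\log(n+1)\rceil$. We may assume that $n$ exceeds a suitable constant: otherwise append variables of weight zero, and fix them to zero afterwards.

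\subsection{Forks}

Let $\sigma_k(x):=x_1+\dots+x_k$ for $0\le k\le n$, and let $\sigma_{n+1}:=\sigma_n$. We compare these counts for a feasible point and an infeasible point, and look at the positions where they stop or start agreeing.

A \emph{triple} is $(k,s,s')$ with $k\in[n+1]$ and integers $0\le s,s'<2^\ell$, where $s'=s$ if $k=n+1$. It is a \emph{fork} of $a\in\{0,1\}^n$ in the following two cases:
\begin{itemize}
\item $k\le n$, and exactly one of the equalities $s=\sigma_{k-1}(a)$ and $s'=\sigma_k(a)$ holds;
\item $k=n+1$ and $s=\sigma_n(a)$.
\end{itemize}
The name comes from the communication game of Grigni and Sipser \cite{GS}. At a fork, a small monotone formula separates the two points.

\begin{lemma}\label{lem:forks}
For every triple one can compute in polynomial time a set $\Psi(k,s,s')$ of $n^{O(1)}$ monotone formulas of size $n^{O(1)}$ such that:
\begin{enumerate}[(i)]
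\item every formula in the set is true at every $x\in K$ with $\sigma_{k-1}(x)=s$ and $\sigma_k(x)=s'$;
\item if the triple is a fork of $a\in\{0,1\}^n\setminus K$, then some formula in the set is false at $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that a fork of $a$ with $k\le n$ has $s'-s\ne a_k$. If $s'-s\notin\{0,1\}$, take the constant false. If $s'=s+1$, take the formula $x_k$. Both properties are clear in these cases.

Let $s'=s$, and put $w_{n+1}:=0$. Define $u_i:=\lceil nw_i/w_k\rceil$ if $i>k$ and $w_k>0$, and $u_i:=0$ otherwise. Then $u\in\{0,\dots,n\}^n$, and for all $x\in\{0,1\}^n$,
\begin{equation}\label{eq:round}
\sum_{i>k}w_ix_i\ \le\ \frac{w_k}{n}\,u^\top x\ \le\ w_k+\sum_{i>k}w_ix_i.
\end{equation}
For $V\in\{0,\dots,n^2\}$, let $\phi_V$ be the formula of (F2) with $\tau=D-Vw_k/n$. Using (F1), let $\Psi(k,s,s)$ consist of $\ind{\sigma_{k-1}(x)\ge s}$ and all the formulas
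\[
\psi_V:=\ind{u^\top x\ge V+1}\vee\phi_V .
\]

For (i), let $x\in K$ have $\sigma_{k-1}(x)=\sigma_k(x)=s$, so that position $k$ contributes no weight. If $u^\top x\le V$, then \eqref{eq:round} gives $\sum_{i<k}w_ix_i\ge D-Vw_k/n$, so $\phi_V(x)$ is true. Hence $\psi_V(x)$ is true in any case.

For (ii), we have $a_k=1$ or $k=n+1$, and $s$ equals $\sigma_{k-1}(a)+1$ or $\sigma_{k-1}(a)$. If $s=\sigma_{k-1}(a)+1$, then $\ind{\sigma_{k-1}(x)\ge s}$ is false at $a$. If $s=\sigma_{k-1}(a)$, take $V=u^\top a$. Since $a\notin K$, \eqref{eq:round} gives
\[
\sum_{i<k}w_ia_i<D-w_k-\sum_{i>k}w_ia_i\le D-\frac{Vw_k}{n}.
\]
So $\psi_V$ is false at $a$.
\end{proof}

\subsection{Selecting a Fork with Non-Negative Weights}

Let $z=(z^1,\dots,z^n)$ consist of $n$ blocks $z^k\in\FF_2^\ell$. Later $z^k$ will be the sum modulo two of the binary expansions of $\sigma_k(x)$ and $\sigma_k(a)$. Put
\[
e_0:=1,\qquad e_k:=\ind{z^k=0}\ \ (k\in[n]),\qquad e_{n+1}:=0,
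\]
and for $k\in[n+1]$ let $\partial_k:=e_{k-1}-e_k$ and $\chi_k:=|\partial_k|$. Thus $\chi_k$ indicates a fork at position $k$, and
\begin{equation}\label{eq:signed}
1=\sum_{k=1}^{n+1}\partial_k .
\end{equation}
Each term of \eqref{eq:signed} is supported on a fork, but it may be negative. We want a similar identity with non-negative terms of the following kind.

\begin{definition}
A \emph{cell} is an affine subspace of $\FF_2^N$, where $N=n^{O(1)}$, of codimension $O(\log n)$. A function $\FF_2^N\to\R$ is \emph{tame} if it is a non-negative combination of the indicators of $n^{O(1)}$ cells, and these cells can be listed in time $n^{O(1)}$. We write $f\preceq f'$ if $f'-f$ is tame.
\end{definition}

All implicit constants below are absolute. We use three immediate rules.
\begin{enumerate}
\item[(T1)] A non-negative function of $O(\log n)$ given $\FF_2$-linear forms is tame.
\item[(T2)] A non-negative combination of $n^{O(1)}$ tame functions is tame, and so is a product of $O(1)$ tame functions.
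\item[(T3)] Composing a tame function with an affine map over $\FF_2$ gives a tame function.
\end{enumerate}
In particular, $\preceq$ is transitive and is preserved under multiplication by a tame function.

\begin{lemma}\label{lem:select}
There are tame functions $q_1,\dots,q_{n+1}$ with $\sum_k\chi_kq_k=1$ for all $z$.
\end{lemma}

The proof needs a tame test of whether a string of $\ell^3$ bits is zero. Any good hash function has small error pointwise. We need more, namely that the error bound holds in the order $\preceq$. We get this by following the proof of the Schwartz-Zippel lemma, with parameters for which each step involves only $O(\log n)$ bits.

\begin{lemma}\label{lem:hash}
There is a tame function $H$ on $\FF_2^{\ell^3}$ with $H(0)=1$ and $\ind{y_j=1}\,H(y)\preceq n^{-5}$ for every coordinate $j$.
\end{lemma}

\begin{proof}
Let $d:=\lceil\sqrt\ell\,\rceil$ and $r:=\lceil\log(6d\ell)\rceil$. Then $d^6\ge\ell^3$, $r=O(\log\ell)$ and $dr=O(\log n)$. Pad $y$ with zeros and read it as the list of coefficients of a polynomial $p_y(X_1,\dots,X_6)$ over $\FF_{2^r}$, of degree less than $d$ in each variable. Define
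\[
h(y):=\E_{\rho}\,\ind{p_y(\rho)=0},\qquad \rho\text{ uniform in }\FF_{2^r}^6 .
\]
For fixed $\rho$, the map $y\mapsto p_y(\rho)$ is $\FF_2$-linear. So $h$ is an average of $2^{6r}$ indicators of subspaces of codimension at most $r$, and $h(0)=1$.

Let $y_j$ be the coefficient of $X_1^{j_1}\cdots X_6^{j_6}$. For $0\le t\le6$, let $v_t\in\FF_{2^r}$ be the coefficient of $X_{t+1}^{j_{t+1}}\cdots X_6^{j_6}$ in $p_y(\rho_1,\dots,\rho_t,X_{t+1},\dots,X_6)$. Then $v_0=y_j$ and $v_6=p_y(\rho)$. For fixed $\rho$, the values $v_0,\dots,v_6$ are given by $7r$ linear forms in $y$. Hence (T1) yields
\[
\ind{v_0\ne0}\,\ind{v_6=0}\ \preceq\ \sum_{t=1}^6\ind{v_{t-1}\ne0}\,\ind{v_t=0}.
\]
Now fix only $\rho_1,\dots,\rho_{t-1}$. Then $v_t$ is a polynomial of degree less than $d$ in $\rho_t$. Its coefficients are given by $dr$ linear forms in $y$, and one of these coefficients is $v_{t-1}$. If $v_{t-1}\ne0$, the polynomial has fewer than $d$ roots. So (T1) yields
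\[
\E_{\rho_t}\,\ind{v_{t-1}\ne0}\,\ind{v_t=0}\ \preceq\ d/2^r .
\]
Averaging the two displays over $\rho$ gives $\ind{y_j=1}\,h\preceq 1/\ell$. Multiplying by $\ind{y_j=1}$, we see that $\ind{y_j=1}(\ell^{-1}-h)$ is tame.

Let $T:=\lceil5\log n/\log\ell\rceil$ and $H:=h^T$. For $t\le T$, the power $h^t$ is an average of $2^{6rt}$ indicators of subspaces of codimension at most $rt$. Since $rT=O(\log n)$, all these powers are tame. Therefore
\[
\ell^{-T}-\ind{y_j=1}H=\ind{y_j=0}\,\ell^{-T}+\ind{y_j=1}(\ell^{-1}-h)\sum_{t=0}^{T-1}\ell^{-t}h^{T-1-t}
\]
is tame. Finally, $\ell^{-T}\le n^{-5}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:select}]
We first find a fork with a decision tree. Its leaves have too large a codimension, so we replace them by the test $H$. Then we use \eqref{eq:signed} to cancel the error exactly.

\medskip\noindent\emph{The decision tree.}
The tree queries single bits of $z$. It maintains a pair $i<i'$ with $e_i=1$ and $e_{i'}=0$, starting from $(0,n+1)$. In one round it chooses $i=i_0<i_1<\dots<i_s=i'$, with $s\le\ell$ and all gaps at most $\lceil(i'-i)/\ell\rceil$. It reads the bits of $z^{i_1},\dots,z^{i_{s-1}}$ in order until it sees a one. If this happens in block $i_t$, the new pair is $(i_{t-1},i_t)$. If it never happens, the new pair is $(i_{s-1},i_s)$. The tree stops when $i'=i+1$.

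There are at most $\lceil\log(n+1)/\log\ell\rceil\le\ell$ rounds. Each has fewer than $\ell^2$ queries and at most $\ell^2$ outcomes. So the depth is at most $\ell^3$, there are at most $\ell^2(n+1)^2$ leaves, and there are at most $n^3$ nodes. Each leaf $v$ has an index $k=k(v)$ such that the answers on its path that concern the blocks $k-1$ and $k$ already force $\chi_k=1$.

\medskip\noindent\emph{An approximate partition.}
Suppose that a node $v$ is reached by querying the bits $z_{j_1},\dots,z_{j_t}$ and receiving the answers $p_1,\dots,p_t$. Define
\[
y^v:=(z_{j_1}+p_1,\dots,z_{j_t}+p_t,0,\dots,0)\in\FF_2^{\ell^3},\qquad H_v:=H(y^v).
\]
If $v$ is not the root, let $\mu_v:=\ind{y^v_t=1}$. By (T3), $H_v$ is tame and $\ind{y^v_j=1}H_v\preceq n^{-5}$ for all $j$.

At the root, $H_v=1$. For an inner node $v$ and any $z$, exactly one of its two children $v'$ has $\mu_{v'}=0$, and that child has $y^{v'}=y^v$. Hence $H_v=\sum_{v'}(1-\mu_{v'})H_{v'}$, with the sum over both children. Summing over all inner nodes gives
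\[
1=\sum_{v\text{ leaf}}H_v-\sum_{v\ne\text{root}}\mu_vH_v .
\]
Let $G_k$ be the sum of $H_v$ over the leaves with $k(v)=k$, and let $G:=\sum_k\chi_kG_k$. Each $G_k$ is tame, and
\[
R:=1-G=\sum_{v\text{ leaf}}(1-\chi_{k(v)})H_v-\sum_{v\ne\text{root}}\mu_vH_v .
\]
Both sums are tame, and the second is $\preceq n^{-2}$. For a leaf $v$, (T1) gives $1-\chi_{k(v)}\preceq\sum_j\ind{y^v_j=1}$, where $j$ runs over the at most $2\ell$ queries on the path to $v$ that concern the blocks $k(v)-1$ and $k(v)$. So the first sum is $\preceq2\ell n^{-2}$. With $\theta:=1/(n+1)$ and $n$ large, we conclude that
\begin{equation}\label{eq:small}
\theta/2+R\quad\text{and}\quad\theta/2-R\quad\text{are tame.}
\end{equation}

\medskip\noindent\emph{Cancelling the error.}
Let $X:=\sum_k\chi_k$, and define
\[
q_k:=G_k(1-\theta X)+\theta+(\partial_k-\theta)R .
\]
By $\chi_k\partial_k=\partial_k$ and \eqref{eq:signed},
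\[
\sum_k\chi_kq_k=G(1-\theta X)+\theta X(1-R)+R=G+R=1 .
\]
It remains to check that $q_k$ is tame. The factor $1-\theta X=\theta\sum_j(1-\chi_j)$ is tame by (T1) and (T2). Moreover,
\[
\theta+(\partial_k-\theta)R=\sum_{s\in\{-1,0,1\}}\ind{\partial_k=s}\,\bigl(\theta+(s-\theta)R\bigr),
\]
and each $\theta+(s-\theta)R$ is tame by \eqref{eq:small}, because $|s-\theta|\le2$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:unity}}\label{sect:proofunity}

\paragraph{The Cells}
Write $\chi_k$ as a sum of indicators of cells that fix the blocks $k-1$ and $k$ (those among them that exist), and multiply out the identity of Lemma~\ref{lem:select}. We obtain a list $\C_0$ of $n^{O(1)}$ pairs $(k,C)$ and numbers $\lambda_{k,C}\ge0$ with
\begin{equation}\label{eq:cells}
1=\sum_{(k,C)\in\C_0}\lambda_{k,C}\,\ind{z\in C}\qquad\text{for all }z\in\FF_2^{n\ell}.
\end{equation}
On the cell $C$, the blocks $k-1$ and $k$ are constant and $\chi_k=1$. Let $\C$ consist of all pairs $(k,C')$ where $(k,C)\in\C_0$ and $C'$ is a translate of $C$. A cell has only $n^{O(1)}$ translates, so $|\C|=n^{O(1)}$.

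Each pair in $\C$ determines a triple $(k,s,s')$, by reading its two constant blocks as binary numbers. Here $s=0$ if $k=1$, and $s'=s$ if $k=n+1$. For $x\in\{0,1\}^n$, let $\beta(x)\in\FF_2^{n\ell}$ be the list of the binary expansions of $\sigma_1(x),\dots,\sigma_n(x)$.

\paragraph{The Family $\G$}
For each $(k,C)\in\C$, take a separate copy of every non-constant formula in $\Psi(k,s,s')$. Define a function $g_\gamma$ on $K$ for every node $\gamma$ of this copy, from the root down. We write $\gamma(x)$ for the value of the subformula at $\gamma$, and $\gamma',\gamma''$ for the children of $\gamma$.
\begin{itemize}
\item At the root, $g_\gamma(x):=\ind{\beta(x)\in C}$.
\item At an $\wedge$-node, $g_{\gamma'}:=g_\gamma$ and $g_{\gamma''}:=g_\gamma$.
\item At an $\vee$-node, $g_{\gamma'}(x):=g_\gamma(x)\gamma'(x)$ and $g_{\gamma''}:=g_\gamma-g_{\gamma'}$.
\end{itemize}
These functions are 0/1-valued. By Lemma~\ref{lem:forks}(i) and induction, $g_\gamma(x)\le\gamma(x)$ on $K$. Let $\G$ consist of the functions at the leaves, each labelled by the index of the variable at its leaf.

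\paragraph{The Identity for a Cover}
Let $J$ be a cover, and let $a\notin K$ be the incidence vector of $[n]\setminus J$. Translating \eqref{eq:cells} gives
\begin{equation}\label{eq:translated}
1=\sum_{(k,C)\in\C_0}\lambda_{k,C}\,\ind{\beta\in C+\beta(a)}\qquad\text{for all }\beta\in\FF_2^{n\ell}.
\end{equation}
Consider one term, with $\beta=\beta(x)$ and $x\in K$. Since $\chi_k=1$ on $C$, the triple of $(k,C+\beta(a))$ is a fork of $a$. By Lemma~\ref{lem:forks}(ii), one of its formulas $\psi$ is false at $a$.

If $\psi$ is the constant false, the term vanishes on $K$ by Lemma~\ref{lem:forks}(i). Otherwise, descend from the root of $\psi$ through nodes that are false at $a$, taking both children of an $\vee$-node and one false child of an $\wedge$-node. This writes the term as a sum of leaf functions whose variables are false at $a$. Their labels are in $J$, which proves \eqref{eq:unity}.\qed

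\section{Derivation of Pitch Inequalities for General Covering Problems}\label{sect:pitch}

We now return to the system $Ax\ge b$ and prove the main result.

\begin{theorem}\label{th:main}
Consider a covering problem with arbitrary $A\in\Q_+^{m\times n}$ and $b\in\Q_+^m$, and let $\pi\ge1$.
\begin{enumerate}[(a)]
\item There is a set $\Ss$ of $m^\pi n^{O(\pi)}$ polynomials such that every valid inequality of pitch at most $\pi$ has an $\Ss$-$\sos$ certificate.
\item There is a polytope $Q$ with $\F\subseteq Q\subseteq P$ that satisfies all these inequalities and has an extended formulation of size $m^\pi n^{O(\pi)}$. The formulation can be constructed deterministically, in time polynomial in this bound and in the encoding length of $(A,b)$.
\end{enumerate}
\end{theorem}

Both parts use the induction on the pitch from \cite{FHW}. Let $c^\top x\ge\delta$ be valid and of pitch at most $p$. If $\delta\le0$, which is always the case for $p=0$, the inequality follows from $x\ge0$. Otherwise, two facts hold.
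\begin{enumerate}
\item[(P1)] The set $\supp(c)$ is a cover of some row of $Ax\ge b$. Indeed, the incidence vector of its complement violates the inequality, so it is not in $\F$.
\item[(P2)] For $i\in\supp(c)$, the inequality $\sum_{j\ne i}c_jx_j\ge\delta-c_i$ is valid and has pitch at most $p-1$. It has the same slack as $c^\top x\ge\delta$ when $x_i=1$.
\end{enumerate}

\subsection{Proof of Theorem~\ref{th:main}(a)}

Let $\G_A$ be the union of the families of Theorem~\ref{th:unity} for the $m$ rows. We restrict each function to $\F$ and extend it by zero to $\{0,1\}^n$. Let $f_0:=\ind{x\in\F}$, and let $\Ss_p$ consist of the products of $f_0$ with at most $p$ members of $\G_A$.

We claim that for a valid inequality of pitch at most $p$, the function $f_0\cdot(c^\top x-\delta)$ is a non-negative combination of functions $s$ and $sx_j$ with $s\in\Ss_p$. This is clear if $\delta\le0$. Otherwise (P1) and Theorem~\ref{th:unity} give
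\[
f_0\cdot(c^\top x-\delta)=\sum_{g:\ i(g)\in\supp(c)}\lambda_g\,g\,f_0\cdot\Bigl(\sum_{j\ne i(g)}c_jx_j-(\delta-c_{i(g)})\Bigr),
\]
and the claim follows from (P2) by induction. The functions $s$ and $sx_j$ are 0/1-valued, so they equal their own squares.

It remains to treat the infeasible points. For $r\in[m]$, let $f_r(x):=(b_r-A_rx)^{-1/2}$ if $r$ is the first row violated by $x$, and $f_r(x):=0$ otherwise. For $\delta>0$,
\[
(1-f_0)(c^\top x-\delta)=\sum_jc_j\bigl((1-f_0)x_j\bigr)^2+\delta\sum_{r=1}^m f_r^2\cdot(A_rx-b_r).
\]
So we can take for $\Ss$ the functions $s$ and $sx_j$ with $s\in\Ss_\pi\cup\{1,1-f_0\}$ and $j\in[n]$, together with $f_1,\dots,f_m$.\qed

\subsection{An Explicit Linear Program}

To write down a linear program efficiently, we avoid computing all linear dependencies among these functions. We impose only the ones used in Section~\ref{sect:proofunity}. The result is a single lifting step that enforces the disjunctions of all covers at once.

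\begin{proposition}\label{prop:operator}
Let $K$ be as in Section~\ref{sect:unity}, and let $Q\subseteq[0,1]^n$ be a polytope given by an extended formulation of size $M$. One can construct in polynomial time an extended formulation of size $n^{O(1)}M$ for a polytope $N_K(Q)$ with $K\cap Q\subseteq N_K(Q)\subseteq Q$ and
\begin{equation}\label{eq:disj}
N_K(Q)\subseteq\conv\bigcup_{i\in J}\{x\in Q:x_i=1\}\qquad\text{for every cover }J.
\end{equation}
\end{proposition}

\begin{proof}
For each cell $C$ occurring in $\C$, compute the Fourier expansion
\[
\ind{\beta\in C}=\sum_{\xi\in\FF_2^{n\ell}}\widehat C(\xi)(-1)^{\xi^\top\beta}.
\]
If $C$ has codimension $r$, there are $2^r=n^{O(1)}$ non-zero coefficients, each equal to $\pm2^{-r}$, and they are found by linear algebra over $\FF_2$. Introduce vectors of variables $Z_\xi$, $Y_C$ and $Y_\gamma$ in $\R^{n+1}$: one for each $\xi$ that occurs, one for each cell, and one for each node of each formula copy. Let $N_K(Q)$ be the set of $x\in Q$ for which the following system is feasible:
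\begin{align*}
&Z_0=(1,x),\quad Y_C=\textstyle\sum_\xi\widehat C(\xi)Z_\xi&&\text{for every }(k,C)\in\C;\\
&Y_C=0&&\text{if $(k,C)$ has the constant false among its formulas};\\
&Y_\gamma=Y_C&&\text{at the root of every formula copy for $(k,C)$};\\
&Y_\gamma=Y_{\gamma'}=Y_{\gamma''}&&\text{at every $\wedge$-node};\\
&Y_\gamma=Y_{\gamma'}+Y_{\gamma''}&&\text{at every $\vee$-node};\\
&Y_\gamma\in\cone(\{x'\in Q:x'_i=1\})&&\text{at every leaf with variable $x_i$}.
\end{align*}
The last three lines are the construction of \cite{FHW}, which goes back to an idea of Hrube\v{s} \cite{Hru}. The size and the construction time are as claimed.

If $x\in K\cap Q$, a solution is given by $Z_\xi=(-1)^{\xi^\top\beta(x)}(1,x)$, $Y_C=\ind{\beta(x)\in C}(1,x)$ and $Y_\gamma=g_\gamma(x)(1,x)$.

Conversely, take any solution and any cover $J$. Identity \eqref{eq:translated} holds on all of $\FF_2^{n\ell}$, so its two sides have the same Fourier coefficients. Hence
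\[
(1,x)=Z_0=\sum_{(k,C)\in\C_0}\lambda_{k,C}\,Y_{C+\beta(a)} .
\]
By the descent in Section~\ref{sect:proofunity}, each $Y_{C+\beta(a)}$ is zero or a sum of vectors $Y_\gamma$ at leaves with labels in $J$. This gives \eqref{eq:disj}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(b)]
Let $K_r:=\{x\in\{0,1\}^n:A_rx\ge b_r\}$, and define
\[
Q_0:=[0,1]^n,\qquad Q_p:=\bigcap_{r=1}^mN_{K_r}(Q_{p-1}).
\]
Each $Q_p$ contains $\F$, and each step multiplies the size by $mn^{O(1)}$. We show by induction that $Q_p$ satisfies every valid inequality $c^\top x\ge\delta$ of pitch at most $p$. We may assume $\delta>0$. By (P1) and \eqref{eq:disj}, a point of $Q_p$ is a convex combination of points of $Q_{p-1}$, each with $x_i=1$ for some $i\in\supp(c)$. By (P2) and the induction hypothesis, these points satisfy the inequality. Take $Q:=Q_\pi\cap P$.
\end{proof}

\section{A Matching Lower Bound}\label{sect:lb}

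The exponent in Theorem~\ref{th:main} has to grow linearly with $\pi$. We deduce this from known lifting theorems by a short reduction.

\begin{theorem}\label{th:lb}
There are constants $\alpha>0$ and $\pi_0$, and set cover instances with $m\le n$ and $n$ arbitrarily large, with the following property. Let $Q$ be a relaxation that satisfies all valid inequalities of pitch at most $\pi$.
\begin{enumerate}[(a)]
\item If $\pi_0\le\pi\le n^\alpha$, every linear program that projects onto $Q$ has at least $n^{\alpha\pi}$ inequalities.
\item If $\pi\ge\pi_0$ is fixed and $n$ is large, every semidefinite program that projects onto $Q$ has matrix order at least $n^{\alpha\pi}$.
\end{enumerate}
\end{theorem}

We use the following results.
\begin{enumerate}
\item[(L1)] \cite{Gri,Sch} There is $\alpha_0>0$ such that, for every large $k$, there are an unsatisfiable 3-CNF $\Phi$ on $k$ variables and a linear functional $\tilde\E$ on the functions on $\{0,1\}^k$ with these properties: $\tilde\E1=1$; $\tilde\E p^2\ge0$ whenever $\deg p\le\alpha_0k$; and $\tilde\E\,\ind{C\text{ is false}}=0$ for every clause $C$ of $\Phi$.
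\item[(L2)] \cite{KMR} There are constants $c_1,c_2>0$ and functions $\Gamma_t:\{0,1\}^t\times\{0,1\}^t\to\{0,1\}$ as follows. Let $f:\{0,1\}^\nu\to\R_+$ have mean $1$, and let $t\ge c_2\log\nu$. Suppose that $f+1/\nu$ is not a sum of non-negative functions of at most $d$ variables each. Then the matrix with entries $f(\Gamma_t(p_1,p'_1),\dots,\Gamma_t(p_\nu,p'_\nu))$, with rows $p$ and columns $p'$, has non-negative rank at least $2^{c_1t(d-8\deg f)}$.
\item[(L3)] \cite{LRS} Fix $f:\{0,1\}^k\to\R_+$ that is not a sum of squares of polynomials of degree at most $d$. Then the matrix with entries $f(u_S)$, for $S\subseteq[N]$ with $|S|=k$ and $u\in\{0,1\}^N$, has positive semidefinite rank $\Omega((N/\log N)^{d/2})$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{th:lb}]
Take $N$ Boolean variables. The set cover instance has a variable $x_l$ for every literal $l$, and a variable $y_C$ for every clause $C$ on three distinct Boolean variables. Its constraints are
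\[
x_v+x_{\neg v}\ge1\quad(v\in[N]),\qquad y_C+\sum_{l\in C}x_l\ge1\quad(\text{all }C).
\]
Thus $m\le n=\Theta(N^3)$. Let $k:=\pi-1$, take $\Phi$ from (L1) without repeated clauses, and place a copy of it on a set $S$ of $k$ variables. Consider the inequality
\begin{equation}\label{eq:hard}
\sum_{v\in S}(x_v+x_{\neg v})+\sum_{C\in\Phi}y_C\ge k+1 .
\end{equation}
It has pitch at most $\pi$, and it is valid. Indeed, the first sum is at least $k$. If it equals $k$, then $x$ encodes an assignment to $S$, and a clause falsified by this assignment has $y_C=1$.

An assignment $u\in\{0,1\}^N$ gives the feasible point $x_l=\ind{l\text{ is true}}$, $y_C=\ind{C\text{ is false}}$. Its slack in \eqref{eq:hard} is $f(u_S)$, where $f$ is the number of falsified clauses of $\Phi$ minus one. By the factorization theorems \cite{Yan,GPT}, it suffices to bound the non-negative rank, respectively the positive semidefinite rank, of the matrix $(f(u_S))_{S,u}$. Since $\tilde\E f=-1$, no function $f+\eta$ with $\eta<1$ is a sum of squares of polynomials of degree at most $d:=\lfloor\alpha_0k\rfloor$. So (L3) gives (b).

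For (a), regard $f$ as a function of $\nu:=k^3$ variables by adding unused ones. Its mean $\mu$ satisfies $0<\mu<\binom k3<\nu$. A non-negative function of $d$ variables is the square of a polynomial of degree at most $d$. Hence $f/\mu$ satisfies the hypothesis of (L2), and it has degree at most $3$. Let $t:=\lfloor\log(N/k)\rfloor$. If $\alpha$ is small enough, then $t\ge c_2\log\nu$ and $t\ge\frac12\log N$.

Name the first $k2^t$ Boolean variables by the pairs $(i,q)\in[k]\times\{0,1\}^t$, in lexicographic order. To a row $p$ associate $S=\{(i,p_i):i\in[k]\}$. To a column $p'$ associate an assignment with $u_{(i,q)}=\Gamma_t(q,p'_i)$. This shows that, up to scaling and repeated rows and columns, the matrix in (L2) is a submatrix of ours. So the non-negative rank is at least $2^{c_1t(d-24)}=n^{\Omega(\pi)}$.
\end{proof}

\section{Chv\'atal-Gomory Cuts and Min-Knapsack}\label{sect:cg}

The CG closure of a polytope is obtained by adding $c^\top x\ge\lceil\delta\rceil$ for every inequality $c^\top x\ge\delta$ that holds on it and has $c$ integral. Let $P^{(t)}$ be the result of $t$ such rounds, starting from $P$.

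Bienstock and Zuckerberg \cite[Lemma 2.1]{BZ06} proved the following for arbitrary $A,b\ge0$ (we use the form stated in \cite[Section 3]{FHW}). If $P'$ is obtained from $P$ by adding all valid inequalities of pitch at most $\lceil t/\ln(1+\eps)\rceil$, then $\min_{P^{(t)}}c^\top x\le(1+\eps)\min_{P'}c^\top x$ for all $c\ge0$. Together with Theorem~\ref{th:main}(b), this gives the following.

\begin{corollary}
For every covering problem, every $t\ge1$ and every $\eps\in(0,1)$, one can construct a relaxation $Q$ with an extended formulation of size $(mn)^{O(t/\eps)}$ such that
\[
\min_{x\in P^{(t)}}c^\top x\le(1+\eps)\min_{x\in Q}c^\top x\qquad\text{for all }c\in\R^n_+ .
\]
For fixed $t$ and $\eps$, the construction takes polynomial time.
\end{corollary}

\subsection{Approximating the Integer Hull for a Fixed Number of Constraints}

When $m$ is fixed, we can replace $P^{(t)}$ by the integer hull. For this we apply Proposition~\ref{prop:operator} also to knapsack constraints derived from the original ones.

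\begin{theorem}\label{th:knapsack}
For every covering problem and every $\eps\in(0,1)$, one can construct a relaxation $Q$ with an extended formulation of size $(mn)^{O(m^2/\eps)}$ such that
\[
\min_{x\in Q}c^\top x\ge(1-\eps)\min_{x\in\F}c^\top x\qquad\text{for all }c\in\R^n_+ .
\]
For fixed $m$ and $\eps$, the construction takes polynomial time. For min-knapsack the size is $n^{O(1/\eps)}$.
\end{theorem}

As in the classical approximation scheme \cite{FC}, we split the items into cheap and expensive ones, and round a vertex of a linear program over the cheap items. The formulations in \cite{BM,Pri} use the costs to single out the expensive items. Ours cannot, and finds them one at a time through cover disjunctions.

\begin{proof}
\emph{The relaxation.} For $r\in[m]$, let
\[
\Lambda_r:=\{0\}\cup\Bigl\{\frac{t}{mA_{ri}}:\ t\in[mn],\ i\in[n],\ A_{ri}>0\Bigr\}.
\]
For $\lambda\in\Lambda_1\times\dots\times\Lambda_m$, put $\omega:=A^\top\lambda$ and split it into a rounded part and an excess:
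\[
u_i:=\min\{n,\lceil\omega_i\rceil\},\qquad w_i:=\max\{0,\omega_i-n\}.
\]
Then
\begin{equation}\label{eq:split}
\omega_i\le u_i+w_i\le\omega_i+1 .
\end{equation}
For an integer $V\in[-n-1,n^2]$, let $K(\lambda,V):=\{x\in\{0,1\}^n:w^\top x\ge\lambda^\top b-V\}$. By \eqref{eq:split}, every $x\in\F$ has $u^\top x\ge V$ or lies in $K(\lambda,V)$. So the polytopes $Q_0:=[0,1]^n$ and
\begin{equation}\label{eq:Qp}
Q_p:=\bigcap_{r=1}^mN_{K_r}(Q_{p-1})\ \cap\ \bigcap_{\lambda,V}\conv\Bigl(\{x\in Q_{p-1}:u^\top x\ge V\}\cup N_{K(\lambda,V)}(Q_{p-1})\Bigr)
\end{equation}
all contain $\F$. Each step multiplies the size by $(mn)^{O(m)}$. We take $Q:=Q_k$ with $k:=\lceil(m+4)/\eps\rceil$.

\medskip\noindent\emph{The induction.}
Let $c\ge0$. We may assume that its minimum over $\F$ is positive, and scale this minimum to $kn$. Round every $c_i$ down to an integer. This does not increase the cost of any point of $Q$, and every point of $\F$ still costs at least $(k-1)n$. Call $i$ \emph{cheap} if $c_i\le n$, and \emph{expensive} otherwise. We prove the following claim, whose case $I=\emptyset$ gives the theorem.

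\begin{quote}
Let $I$ be a set of at most $k$ expensive items. If $x\in Q_{k-|I|}$ and $x_i=1$ for all $i\in I$, then $c^\top x\ge(k-m-4)n$.
\end{quote}

We use downward induction on $|I|$. The case $|I|=k$ is clear. Let $p:=k-|I|\ge1$, and let $E$ be the set of expensive items outside $I$. Whenever $x$ is written as a convex combination of points of $Q_{p-1}$ with positive weights, these points also equal one on $I$. Those among them that equal one on some item of $E$ satisfy the bound, by the induction hypothesis. In particular, if $E$ is a cover of some row, we are done by \eqref{eq:disj}.

Otherwise the linear program
\[
\min\{c^\top z:\ z\in P,\ z_i=1\ (i\in I),\ z_i=0\ (i\in E)\}
\]
is feasible. Let $z^*$ be an optimal vertex. It has at most $m$ fractional coordinates, all cheap. Rounding them up gives a point of $\F$, so
\begin{equation}\label{eq:lpvalue}
c^\top z^*\ge(k-1-m)n .
\end{equation}
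Let $\lambda^*\ge0$ be optimal dual multipliers of the rows, and let $\omega^*:=A^\top\lambda^*$. By complementary slackness, every row with $\lambda^*_r>0$ is tight at $z^*$, and every cheap $i$ satisfies
\begin{equation}\label{eq:cs}
z^*_i<1\ \Rightarrow\ c_i\ge\omega^*_i,\qquad\qquad z^*_i>0\ \Rightarrow\ c_i\le\omega^*_i .
\end{equation}

\medskip\noindent\emph{Choice of $\lambda$ and $V$.}
Let $\lambda_r$ be the largest element of $\Lambda_r$ that is at most $\lambda^*_r$. By the definition of $\Lambda_r$, we have $\lambda_rA_{ri}\ge\min\{n,\lambda^*_rA_{ri}-1/m\}$ for all $r$ and $i$. Also, $\lambda$ is supported on tight rows. Therefore
\begin{equation}\label{eq:omega}
\min\{n,\omega^*_i-1\}\le\omega_i\le\omega^*_i\qquad\text{and}\qquad\lambda^\top b=\omega^\top z^* .
\end{equation}
Let $V:=\lceil u^\top z^*\rceil-n-1$. By \eqref{eq:Qp}, $x$ lies in the convex hull of the two sets that belong to $(\lambda,V)$. It suffices to prove the bound for a point $z$ of either set that equals one on $I$.

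\medskip\noindent\emph{First set: $u^\top z\ge V$.}
Suppose $z_i>z^*_i$. Then $c_i\ge u_i$: this is clear if $i$ is expensive, and for cheap $i$ it follows from \eqref{eq:cs}, \eqref{eq:omega} and the integrality of $c_i$. Suppose $z_i<z^*_i$. Then $i\notin I\cup E$, so $i$ is cheap and $c_i\le\min\{n,\omega^*_i\}\le u_i+1$. Hence $(c-u)^\top(z-z^*)\ge-n$. With \eqref{eq:lpvalue} we get
\[
c^\top z\ge c^\top z^*-n+(V-u^\top z^*)\ge(k-1-m)n-2n-1\ge(k-m-4)n .
\]

\medskip\noindent\emph{Second set: $z\in N_{K(\lambda,V)}(Q_{p-1})$.}
A cheap item with $w_i>0$ has $\omega^*_i>n\ge c_i$, so $z^*_i=1$ by \eqref{eq:cs}. The items of $I$ also have $z^*_i=1$. By \eqref{eq:split} and \eqref{eq:omega},
\[
\sum_{i\notin E}w_i=w^\top z^*\le\omega^\top z^*+n-u^\top z^*<\lambda^\top b-V .
\]
So $E$ is a cover for $K(\lambda,V)$. The bound for $z$ follows from \eqref{eq:disj} and the induction hypothesis.
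\end{proof}

\section{Conclusions and Future Directions}\label{sect:concl}

Large coefficients do not make bounded pitch inequalities harder to enforce. With or without them, the size needed for pitch $\pi$ is polynomial, of degree $\Theta(\pi)$ in the worst case.

The signed identity \eqref{eq:signed} has a consequence of its own. Use it in place of Lemma~\ref{lem:select} in Section~\ref{sect:proofunity}. Then \eqref{eq:unity} holds with integer coefficients of either sign, and hence over every field. So if $J$ is a cover, the constant $1$ lies in the span of the functions with labels in $J$. If $J$ is not a cover, it does not, because all these functions vanish at the incidence vector of $[n]\setminus J$, which is in $K$. Being a cover is an arbitrary weighted threshold condition on $J$. Thus every monotone weighted threshold function has a monotone span program of polynomial size over every field. Equivalently, it has a linear secret sharing scheme with shares of polynomial size. The best previous bound that we know for perfect schemes is $n^{O(\log n)}$ \cite{BW,FG}.

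Several questions remain. We have made no attempt to reduce the constants in the exponents, which are large. We do not know whether weighted threshold functions have monotone formulas of polynomial size. Finally, Theorem~\ref{th:lb} uses many constraints, so it does not exclude relaxations of min-knapsack with gap $1+\eps$ and size $f(\eps)\,n^{O(1)}$.

\end{document}
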